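# Sharp Markov properties of the critical Ising magnetization field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spins of the critical planar Ising model converge to a random distribution $\Phi$, which has a trace on every curve. On the lattice, the spins along a curve decouple its two sides, but the trace retains only macroscopic averages of these spins. We prove that the averages suffice. First, $\Phi$ has the sharp Markov property for every open set $S$: the fields inside and outside $S$ are conditionally independent given the trace on $\partial S$, with no regularity assumption on the boundary. Second, on every closed connected set with more than one point, the trace generates the whole germ $\sigma$-algebra. As a consequence, the restrictions of $\Phi$ to parallel lines form a reversible Markov process, and the Hilbert space of the associated quantum field theory is the $L^2$ space of the time-zero spin field.

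## 1. Introduction

Spatial Markov properties connect random fields with quantum field theory. Nelson [19] built a Hilbert space and a Hamiltonian from a Euclidean Markov field for which reflection in a hyperplane fixes the information on that hyperplane, and he verified these properties for the free field [20]. They are difficult to check for interacting fields, and were soon replaced by reflection positivity [22]. That condition passes easily to limits, but it does not identify the Hilbert space with the functions of the field at time zero; see [27].

Two versions of the Markov property must be distinguished. The *germ* property conditions on an infinitesimal neighborhood of the boundary of a set, and the *sharp* property conditions only on the boundary itself. For Gaussian fields, the germ property amounts to locality of the Cameron–Martin space [17, 23, 24]. The sharp property is more delicate. For example, the Brownian sheet has the germ property, but fails the sharp property for a triangle [9].

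This work concerns the magnetization field $\Phi$ of the critical planar Ising model, constructed by Camia, Garban and Newman [4]. It is non-Gaussian, and its covariance is a multiple of $|x-y|^{-1/4}$. It can therefore be integrated against every measure in the class $\mathcal M$ of finite, positive, compactly supported measures $\nu$ with
$$I(\nu)=\iint|x-y|^{-1/4}\,d\nu(x)\,d\nu(y)<\infty .$$
For a subset $A$ of the Riemann sphere $\hat{\mathbb C}$, let $A_\varepsilon$ be its spherical $\varepsilon$-neighborhood and define the completed $\sigma$-algebras
$$\mathcal F(A)=\sigma\big(\Phi(\nu):\nu\in\mathcal M,\ \operatorname{supp}\nu\subset A\big),\qquad \mathcal F_+(A)=\bigcap_{\varepsilon>0}\mathcal F(A_\varepsilon).$$
We call these the *trace* and the *germ* of $\Phi$ on $A$. A $\sigma$-algebra *splits* two others if they are conditionally independent given it.

**Definition 1.** The field $\Phi$ has the sharp Markov property for an open set $S$ if $\mathcal F(\partial S)$ splits $\mathcal F(\overline S)$ and $\mathcal F(\hat{\mathbb C}\setminus S)$.

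Restrictions of the near-critical field to lines were used in [5] to study its mass spectrum. More recent work relates $\Phi$ to random geometry. In [2] it is built from two-valued sets of the free field and independent signs, and in [3] it is reconstructed from the spin interfaces. The preprint [28] treats reconstruction problems and random-field limits for the interfaces by means of planted measures, which are also the setting of Section 4 below. To our knowledge, it has remained open whether $\Phi$ has the sharp Markov property, even for a half-plane.

The difficulty is that the scaling limit discards almost all information about the spins on a curve, and conditional independence need not survive such a loss. No linear argument can work either. The Gaussian field with the same covariance has the nonlocal Cameron–Martin norm $\int|k|^{7/4}|\hat u(k)|^2dk$, so it lacks even the germ property.

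In Section 3 we state that $\Phi$ has the sharp Markov property for every open set, and that trace and germ coincide on every nondegenerate continuum. The main work is in Section 4. There we observe the spins near the boundary through Gaussian noise, at $n$ widely separated scales. If $v_k$ is the remaining conditional variance, after $k$ scales, of the prediction made from all boundary spins, we show that
$$v_k\le C(v_{k-1}-v_k)^{1/2}+C/n .$$
The key estimate is that the influence of a piece of the boundary is at most a constant times the square root of its harmonic measure. The squares of these influences are thus summable for any boundary.

Several ingredients adapt known ideas. Decorrelation by noisy observations comes from [13, 18]. The disagreement percolation and its cluster swap are those of [1, 25], and crossing estimates for it were proved in [10]; see also [2]. Lemma 2(ii) is a block version of Simon's inequality [26], and the second moment computation in Section 4.4 is in the spirit of [6]. Section 5 proves the main results, Section 6 discusses extensions, and an appendix contains three auxiliary lemmas.

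## 2. Notation and preliminaries

Let $B(y,s)$ be the open disc and $\Lambda_s(y)=y+[-s,s]^2$. The mesh $a$ tends to zero along powers of $2$, and boxes are rounded to the lattice $a\mathbb Z^2$. Constants $c,C$ never depend on $a$. We write $\langle\cdot\rangle$ for the unique Ising Gibbs measure on $a\mathbb Z^2$ at $\beta=\frac12\log(1+\sqrt2)$. The cell of a site $z$ is $z+[0,a)^2$, and $[x]$ is the site whose cell contains $x$. Set
$$X(x)=a^{-1/8}\sigma_{[x]},\qquad \Phi^a(\nu)=\int X\,d\nu,\qquad G_a(x,y)=\langle X(x)X(y)\rangle .$$

We use the FKG and Griffiths inequalities, the Edwards–Sokal coupling, and comparison of boundary conditions for the critical FK-Ising model [15]. We also use standard estimates for harmonic measure [14]. The remaining inputs are the following.

**(I) Scaling limit** [4, 7]. We have $G_a(x,y)\le C|x-y|^{-1/4}$ and $G_a(x,y)\to G(x,y)=c_0|x-y|^{-1/4}$ for $x\ne y$. Also $\langle\sigma_u\sigma_v\rangle\ge c(a/|u-v|)^{1/4}$ for distinct sites. On test functions, $\Phi^a$ converges in law to $\Phi$. The field $\Phi$ is invariant in law under isometries, and $|\phi'|^{1/8}\Phi\circ\phi$ has the law of $\Phi$ for every Möbius map $\phi$.

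**(II) FK annuli** [12]. With wired boundary conditions, a square annulus of fixed aspect ratio has no open crossing with probability at least $c$. An annulus with radii $a\le r\le R$ is crossed with probability at most $C(r/R)^{1/8}$.

**(III) FK quadrilaterals** [8, Theorem 6.1]. Consider a fixed polygonal quadrilateral with two opposite sides wired and the other two free. Map it conformally to the upper half-plane, with wired sides $(-\infty,0]$ and $[1-u,1]$. The probability that these sides are joined converges to
$$\frac{\sqrt{1-\sqrt{1-u}}}{\sqrt{1-\sqrt u}+\sqrt{1-\sqrt{1-u}}}\le C\sqrt u .$$
If $\ell$ is the extremal distance between the wired sides, then $u\le Ce^{-\pi\ell}$, so the limit is at most $Ce^{-\pi\ell/2}$. Wiring the two sides to each other changes only the constant.

**(IV) External fields** [11, Theorem 1.1]. For a ferromagnetic Ising model on a finite graph, a real field $g$, and a field $h$ with values in $[0,\infty]$,
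$$\langle\sigma_x\rangle_{g+h}-\langle\sigma_x\rangle_{g-h}\le2\langle\sigma_x\rangle_h .$$
We apply this in infinite volume by taking limits of boxes with free boundary conditions.

**(V) General RSW** [16, Theorem 1]. For each $\rho\ge1$ there is a homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. For any positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$, if a rectangle of aspect ratio $\rho$ is crossed in the short direction with probability $p$, then it is crossed in the long direction with probability at least $\psi_\rho(p)$.

**(VI) Gaussian inequality** [21]. The correlation $\langle\sigma_{z_1}\cdots\sigma_{z_{2m}}\rangle$ is nonnegative, and it is at most the sum over all pairings of the products of two-point functions.

For $\nu\in\mathcal M$ and mollifiers $\rho_\varepsilon$, the Fourier transform shows that $I(\nu-\nu*\rho_\varepsilon)\to0$. We define $\Phi(\nu)$ as the $L^2$ limit of $\Phi(\nu*\rho_\varepsilon)$. Thus $\mathbb E(\Phi(\nu)-\Phi(\nu'))^2=c_0I(\nu-\nu')$.

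**Lemma 1.**

1. For $\nu_1,\dots,\nu_m\in\mathcal M$, the vector $(\Phi^a(\nu_i))_i$ converges in law to $(\Phi(\nu_i))_i$.
2. For open $O$, the $\sigma$-algebra $\mathcal F(O)$ is generated by $\Phi(f)$, $f\in C_c^\infty(O\cap\mathbb C)$.
3. For Borel sets $A_i$, $i\in\mathbb N$, we have $\mathcal F(\bigcup_iA_i)=\bigvee_i\mathcal F(A_i)$.
4. The family $(\mathcal F(A))_A$ is covariant in law under Möbius maps.

*Proof.* By (I) and dominated convergence, $\langle(\Phi^a(\nu)-\Phi^a(\nu*\rho_\varepsilon))^2\rangle\to c_0I(\nu-\nu*\rho_\varepsilon)$, which gives (1). Statement (2) follows from the definition of $\Phi(\nu)$.

For (3), inner regularity and dominated convergence approximate $\nu$ in energy by finite sums of its restrictions to compact subsets of the $A_i$.

Measures in $\mathcal M$ have no atoms, so by (3) deleting a point from $A$ does not change $\mathcal F(A)$. Away from the pole of $\phi$, the map $\nu\mapsto\phi_*(|\phi'|^{1/8}\nu)$ preserves energy. Hence (4) follows from (I). ∎

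## 3. Markov properties of the field

This section states the main results. Their proofs are given in Section 5.

**Theorem 1.** *Let $K\subset\hat{\mathbb C}$ be closed. The $\sigma$-algebras $\mathcal F(V)$, where $V$ ranges over the components of $\hat{\mathbb C}\setminus K$, are conditionally independent given $\mathcal F(K)$. In particular, $\Phi$ has the sharp Markov property for every open set.*

The second result also applies to sets which separate nothing, such as arcs.

**Theorem 2.** *If $K\subset\hat{\mathbb C}$ is closed and connected and has more than one point, then $\mathcal F_+(K)=\mathcal F(K)$.*

Now write points of the plane as $(x,t)$, and let $\varphi_t(f)=\Phi(f(x)\,dx\otimes\delta_t)$ for $f\in C_c^\infty(\mathbb R)$. Let $\theta$ be the reflection $t\mapsto-t$. The Osterwalder–Schrader Hilbert space is obtained from $L^2(\mathcal F(\{t>0\}))$ with the form $\mathbb E[\overline{\theta F}\,F]$, by dividing out null vectors and completing. Time translations induce a semigroup $e^{-tH}$ on it.

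**Corollary 1.** *The process $(\varphi_t)_{t\in\mathbb R}$ is stationary, reversible and Markov. The Osterwalder–Schrader Hilbert space is $L^2(\sigma(\varphi_0))$, the vacuum is the constant $1$, and $e^{-tH}$ is the transition semigroup. In particular, the bounded functions of the time-zero spin field form a maximal abelian algebra for which the vacuum is cyclic.*

All three statements rest on the following proposition.

**Proposition 1.** *Let $\Omega\subset\hat{\mathbb C}$ be a simply connected domain whose complement has more than one point. If $F$ is bounded and $\mathcal F(\Omega)$-measurable, then $\mathbb E[F\mid\mathcal F_+(\hat{\mathbb C}\setminus\Omega)]$ is $\mathcal F(\partial\Omega)$-measurable.*

## 4. Noisy observations of the spins

### 4.1. Disagreement percolation

For a real field $h$ with finite support, let $\langle\cdot\rangle_h$ have density proportional to $\exp(\sum_z h_z\sigma_z)$ with respect to $\langle\cdot\rangle$. Take independent samples $\sigma,\sigma'$ from it and put $q=(\sigma-\sigma')/2$. Using independent coins, open each edge $uv$ with $q_u=q_v\neq0$ with probability $1-e^{-4\beta}$. Denote the joint law by $\mathbf P_h$.

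An open edge is *positive* if $q=1$ at its endpoints. We write $x\leftrightarrow A$ if $q_x=1$ and $x$ is joined to a site of $A$ by positive edges. These events are increasing in $(\sigma,-\sigma',\text{coins})$, so they are positively associated.

With $\tau=(\sigma+\sigma')/2$, the Boltzmann weight of the pair is
$$\exp\Big(2\beta\sum_{uv}(q_uq_v+\tau_u\tau_v)+2\sum_zh_z\tau_z\Big).$$
Given $\tau$, the variable $q$ is therefore a zero-field Ising model with coupling $2\beta$ on $\{\tau=0\}$, and the open edges are its Edwards–Sokal edges. Hence exchanging $\sigma$ and $\sigma'$ on a finite open cluster preserves $\mathbf P_h$.

In particular, suppose that $\sigma$ is pinned to $+1$ and $\sigma'$ to $-1$ on a set $A$, and that the clusters avoiding $A$ are finite. Then the probability of $x\leftrightarrow A$ equals the mean of $q_x$. Taking $A=\partial\Lambda_s(x)$ and using monotonicity, (IV) and (II), we obtain
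$$\mathbf P_h\big(x\leftrightarrow\partial\Lambda_s(x)\ \big|\ \text{configuration outside the interior of }\Lambda_s(x)\big)\le C(a/s)^{1/8}.\tag{1}$$
Thus all clusters are finite.

For a function $H$ of the spins, let $\operatorname{osc}_BH$ be the largest change of $H$ caused by altering the spins in $B$.

**Lemma 2.** *For every $h$ the following hold.*

(i) $\operatorname{Cov}_h(\sigma_x,\sigma_z)=4\mathbf P_h(x\leftrightarrow z)$.

(ii) *If $H$ depends only on the spins in finitely many bounded sets $B_j$, then*
$$\operatorname{Cov}_h(\sigma_x,H)\le2\sum_j\operatorname{osc}_{B_j}(H)\,\mathbf P_h(x\leftrightarrow B_j).$$

(iii) *If $|x-w|\ge d\ge10r\geq 10a$, then $\mathbf P_h(x\leftrightarrow B(w,2r))\le C(ar/d^2)^{1/8}$.*

*Proof.* The covariance in (i) equals $2\mathbf E_h[q_xq_z]$. By the cluster swap, only configurations in which $x$ and $z$ lie in one cluster contribute, and the two signs of that cluster are equally likely.

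For (ii), let $\hat\sigma$ be $\sigma$ flipped on the open cluster of $x$. The swap gives
$$\operatorname{Cov}_h(\sigma_x,H)=2\mathbf E_h[q_xH(\sigma)]=\mathbf E_h[q_x(H(\sigma)-H(\hat\sigma))].$$
The last difference is at most the sum of $\operatorname{osc}_{B_j}H$ over the sets $B_j$ that meet the cluster.

For (iii), pin $(\sigma,\sigma')$ to $(+1,-1)$ on $B(w,2r)$, which increases the probability. By (IV), the result is at most the zero-field magnetization at $x$ when the disc is pinned to $+1$. This is an FK connection probability. Apply (II) in disjoint annuli around $x$ and $w$. ∎

The next lemma compares reaching a disc with reaching one site in it.

**Lemma 3.** *Let $W'$ be a set of points with mutual distances at least $r$, and assume that*
$$\operatorname{supp}h\cap B(w,10r)\subset\bigcup_{w'\in W'}B(w',r/50).$$
*Let $z\in B(w,r)$ be a site with $\operatorname{dist}(z,W')\ge r/4$, and let $x\notin B(w,10r)$. If $a/r$ is small, then, with absolute constants,*
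$$c\,\mathbf P_h(x\leftrightarrow B(w,2r))\le(r/a)^{1/8}\operatorname{Cov}_h(\sigma_x,\sigma_z)\le C\,\mathbf P_h(x\leftrightarrow B(w,2r)).$$

*Proof.* Put $s=r/20$, so that $h$ vanishes on $\Lambda_{2s}(z)\subset B(w,2r)$. If $x\leftrightarrow z$, then $x$ reaches $\partial\Lambda_s(z)$ from outside and $z$ reaches it from inside. The upper bound follows from (1) and Lemma 2(i).

For the lower bound, take the circle $|y-w|=3r$ together with a radial segment from $z$ to this circle. Wherever this set enters a disc $B(w',r/10)$ with $w'\in W'$, replace that part by the boundary of the disc. The resulting set is connected, contains $z$, surrounds $B(w,2.5r)$, has length at most $Cr$, and stays at distance at least $r/20$ from $\operatorname{supp}h$.

Place a bounded number of overlapping rectangles of size comparable to $r/1000$ along this set and around $z$. Choose them so that positive crossings of all of them produce one cluster with two circuits: one in $B(w,4r)$ surrounding $B(w,2r)$, and one in $\Lambda_s(z)$ surrounding $z$.

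By Lemma 6 in the appendix, each crossing has probability at least $c$, and $z\leftrightarrow\partial\Lambda_s(z)$ has probability at least $c(a/r)^{1/8}$. These events, together with $x\leftrightarrow B(w,2r)$, imply $x\leftrightarrow z$. Positive association completes the proof. ∎

### 4.2. The influence of the boundary

In Sections 4.2 and 4.3, let $\Omega$ be a simply connected domain containing $\infty$ whose boundary $K$ has more than one point. Thus $K$ is compact and connected. Fix a nonzero $f\in C_c(\Omega\cap\mathbb C)$ with $f\ge0$, and a point $x_0\in\operatorname{supp}f$.

Choose a compact connected set $L\subset\Omega$ containing $\infty$ and a neighborhood of $\operatorname{supp}f$, and a Jordan domain $\Omega'$ with $L\subset\Omega'\Subset\Omega$. Choose $d>0$ smaller than both the distance from $\operatorname{supp}f$ to the complement of $L$ and the distance from $L$ to $K$. Constants may depend on these data.

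A *polygonal domain* is the exterior $P$ of a simple closed path in some dyadic grid, with $\Omega'\subset P\Subset\Omega$. Let $\omega_P$ be its harmonic measure seen from $x_0$, and put
$$m_P=\langle\Phi^a(f)\mid\sigma_z,\ z\notin P\rangle .$$
This is an increasing function of the spins on $\partial P$.

**Proposition 2.** *There are $C,r_0>0$ such that, for every polygonal domain $P$, every $w\in K$ and every $r\le r_0$,*
$$\limsup_{a\to0}\ \operatorname{osc}_{B(w,2r)}m_P\le C\,\omega_P(B(w,12r))^{1/2}\le Cr^{1/4}.$$

*Proof.* Write $\varepsilon=\omega_P(B(w,12r))$. Since $\partial P$ is connected and surrounds $K$, Beurling's estimate gives $\varepsilon\le Cr^{1/2}$. This is the second inequality.

Choose concentric closed squares with dyadic corners such that
$$B(w,2r)\subset S_1\subset S_2\subset B(w,6r).$$
We require that their half-sides differ by at least $r$ and that none of their sides lies on a grid line of $P$. We may assume that $\partial P$ meets $S_1$.

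Let $P_0$ be the component of $P\setminus S_2$ containing $L$. Its boundary in $P$ consists of finitely many crosscuts $\gamma_i\subset\partial S_2$. Let $U_i$ be the component of $P\setminus\gamma_i$ not containing $L$. The sets $\overline U_i$ are disjoint, and the sets $A_i=\overline U_i\cap\partial P\cap S_1$ partition $\partial P\cap S_1$.

We alter the spins on one $A_i$ at a time, regarding the other boundary spins as an external field. Monotonicity, (IV) and the Griffiths inequality give
$$\operatorname{osc}_{B(w,2r)}m_P\le2\sum_i\int a^{-1/8}f(x)\,\phi_i([x]\text{ is joined to }A_i)\,dx.\tag{2}$$
Here $\phi_i$ is the FK measure on the lattice graph in $\overline P$, with $A_i$ wired and the rest of $\partial P$ free. A path from $[x]$ to $A_i$ must cross three edge-disjoint regions. We bound each crossing probability conditionally on all other edges.

*Near $x$.* The path leaves $\Lambda_{d/2}([x])\subset L$. By (II), this has conditional probability at most $Ca^{1/8}$.

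*Behind $\gamma_i$.* The path crosses the annulus between $\partial S_2$ and $\partial S_1$ inside $N_i=\overline U_i\cap(S_2\setminus\operatorname{int}S_1)$. Consider the FK measure on $\bigcup_iN_i$ with $\partial S_1\cup\partial S_2$ wired into one vertex and with free conditions on $\partial P$. Let $p_i$ be the probability that $N_i$ is crossed under this measure. By comparison of boundary conditions, $p_i$ bounds the conditional probability in question.

The graphs $N_i$ share only the wired vertex, so their configurations are independent. They are also dominated by the wired measure on the full annulus. Thus (II) gives $\prod_i(1-p_i)\ge c$, and so
$$\sum_ip_i\le C.\tag{3}$$

*Between $L$ and $\gamma_i$.* Let $g$ map $P$ conformally onto the unit disc with $g(x_0)=0$. Since $\Omega'\subset P$, the Schwarz–Pick lemma gives $g(L)\subset\{|z|\le1-2c_1\}$, with $c_1>0$ independent of $P$.

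A Brownian motion started on $\gamma_i$ has probability at least $c$ of making a loop around $B(w,6r)$ before leaving $B(w,12r)$. Such a loop meets $\partial P$. Hence a Brownian motion started at $x_0$ hits $\gamma_i$ before $\partial P$ with probability at most $C\varepsilon$.

In the unit disc, a crosscut of diameter $\delta$ is hit from the origin with probability at least $c\delta$. Therefore $\operatorname{diam}g(\gamma_i)\le C\varepsilon$. For small $r_0$ it follows that $g(\overline U_i)\subset B(\zeta,C_1\varepsilon)$ for some $\zeta$ on the unit circle.

Choose two crosscuts of $P$ that are dyadic lattice paths, and whose images separate $\zeta$ from $0$ and lie in
$$\{2C_1\varepsilon<|z-\zeta|<3C_1\varepsilon\}\quad\text{and}\quad\{c_1/2<|z-\zeta|<c_1\},$$
respectively. They bound a polygonal quadrilateral, disjoint from $L$ and $\overline U_i$, whose other two sides are free. By comparison with a half-annulus, the extremal distance between the crosscuts is at least $\pi^{-1}\log(c_1/(6C_1\varepsilon))$. By (III), the conditional probability of crossing this quadrilateral is at most $C\varepsilon^{1/2}+o(1)$.

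The number of crosscuts does not depend on $a$. Multiplying the three bounds in (2) and using (3) proves the first inequality. ∎

### 4.3. Reducing the conditional variance

A finite, compactly supported measure $\lambda$ defines the observations
$$Y_z=\sqrt{t_z}\,\sigma_z+\xi_z,\qquad t_z=a^{-1/4}\lambda(z+[0,a)^2),\tag{4}$$
at the sites with $t_z>0$. The $\xi_z$ are independent standard Gaussians, independent of $\sigma$. Since $\sigma_z^2=1$, the law of $\sigma$ given any subfamily of the observations is $\langle\cdot\rangle_h$, where $h_z=\sqrt{t_z}\,Y_z$ on that subfamily and $h_z=0$ elsewhere.

**Lemma 4.** *Let $\mathcal G\subset\mathcal G'$ be generated by subfamilies of the observations, and let $A,B$ be bounded increasing functions of $\sigma$. Then*
$$\mathbb E\operatorname{Cov}(A,B\mid\mathcal G')\le\mathbb E\operatorname{Cov}(A,B\mid\mathcal G).$$

*Proof.* The right side minus the left side equals $\mathbb E\operatorname{Cov}(\mathbb E[A|\mathcal G'],\mathbb E[B|\mathcal G']\mid\mathcal G)$. By FKG, both conditional expectations increase with the additional observations. These observations are increasing functions of $(\sigma,\xi)$, and so they are positively associated given $\mathcal G$. ∎

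**Proposition 3.** *For every $n\ge2$ there are a polygonal domain $P$ and a finite measure $\lambda$ on $K$, with $\sup_{y,s}\lambda(B(y,s))/s<\infty$, such that*
$$\limsup_{a\to0}\ \mathbb E\operatorname{Var}(m_P\mid Y)\le Cn^{-1/2}.$$
*The constant $C$ does not depend on $n$.*

*Proof.* Decrease $r_0$ so that $r_0\le\min(1,d/20,\operatorname{diam}K/10)$. For $1\le k\le n$, put $r_k=(r_{k-1}/n)^{48}$ and let $W_k$ be a maximal $r_k$-separated subset of $K$. Then $|W_k|\le Cr_k^{-2}$.

For $w\in W_k$, Lemma 7 in the appendix provides a probability measure $\nu_{k,w}$ on $K\cap\overline B(w,r_k/100)$ with three properties:

- $I(\nu_{k,w})\le Cr_k^{-1/4}$;
- for $r_n\le s\le r_k$, its support is covered by $C(r_k/s)^{1/3}$ discs of radius $s$;
- $\sup_{y,s}\nu_{k,w}(B(y,s))/s<\infty$.

Call $w\in W_k$ *good* if $B(w,11r_k)$ avoids the supports of all $\nu_{k',w'}$ with $k'<k$, and *bad* otherwise. The covering property shows that
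$$\#\{\text{bad points of }W_k\}\le Cn\,r_{k-1}^{-2}\,r_k^{-1/3}.\tag{5}$$
Define
$$\lambda=\sum_{k=1}^n\ \sum_{w\in W_k\text{ good}}r_k^{1/4}\nu_{k,w},$$
and choose $P$ so that every point of $\partial P$ is within distance $r_n$ of $K$. The summands of $\lambda$ have disjoint compact supports. Hence, for small $a$, each observed site belongs to exactly one summand and lies outside $\overline P$.

Let $v_k$ be the expected conditional variance of $m_P$ given the observations from the first $k$ scales. We claim that, for small $a$,
$$v_k\le C(v_{k-1}-v_k)^{1/2}+C/n.\tag{6}$$

Fix $k$, write $r=r_k$, and list the good points of $W_k$ as $w_1,\dots,w_N$. Let $\mathcal G_j$ be generated by the observations from the earlier scales and from $w_1,\dots,w_j$, and let $h_j$ be the corresponding field. Put $F=\Phi^a(f)$ and
$$V_j=\mathbb E\operatorname{Var}(m_P\mid\mathcal G_j),\qquad \pi_j(w)=\mathbb E\int a^{-1/8}f(x)\,\mathbf P_{h_j}([x]\leftrightarrow B(w,2r))\,dx .$$
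Thus $V_0=v_{k-1}$ and $V_N=v_k$.

*Step 1: an upper bound for $V_N$.* The observations concern sites outside $P$, so
$$\operatorname{Var}(m_P\mid\mathcal G_N)=\operatorname{Cov}(F,m_P\mid\mathcal G_N).$$
The discs $B(w,2r)$, $w\in W_k$, cover $\partial P$. With $c_w=\operatorname{osc}_{B(w,2r)}m_P$, Lemma 2(ii) gives
$$V_N\le2\sum_{w\in W_k}c_w\,\pi_N(w).$$

The discs $B(w,12r)$ have bounded overlap. Proposition 2 therefore gives $\sum_wc_w^2\le C$ and $c_w\le Cr^{1/4}$ for small $a$. Lemma 2(iii) gives $\pi_N(w)\le Cr^{1/8}$. By (5), the bad points contribute at most
$$Cn\,r_{k-1}^{-2}\,r^{1/4+1/8-1/3}=Cn\,r_{k-1}^{-2}\,r^{1/24}=C/n .$$
Applying Cauchy–Schwarz to the good points, we obtain
$$V_N\le C\Big(\sum_{j=1}^N\pi_N(w_j)^2\Big)^{1/2}+C/n.\tag{7}$$

*Step 2: from connections to covariances.* Let
$$M_j=r^{1/8}\Phi^a(\nu_{k,w_j}),\qquad b_j=\mathbb E\operatorname{Cov}(F,M_j\mid\mathcal G_{j-1}),$$
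and let $p=[w_j+r/2]$. This site is at distance at least $r/4$ from $W_k$.

Since $w_j$ is good, the fields $h_N$ and $h_{j-1}$ satisfy the hypothesis of Lemma 3 around $w_j$, with $W'=\{w_1,\dots,w_N\}$ and $W'=\{w_1,\dots,w_{j-1}\}$ respectively. Lemma 3, Lemma 4, and Lemma 3 again give
$$\pi_N(w_j)\le C\Big(\frac ra\Big)^{1/8}\mathbb E\operatorname{Cov}(F,\sigma_p\mid\mathcal G_N)\le C\Big(\frac ra\Big)^{1/8}\mathbb E\operatorname{Cov}(F,\sigma_p\mid\mathcal G_{j-1})\le C\pi_{j-1}(w_j).$$

For the field $h_{j-1}$, Lemma 3 also applies to every site $z$ entering $M_j$, because these sites are at distance at least $r/4$ from $w_1,\dots,w_{j-1}$. Averaging its lower bound over $z$ gives $\pi_{j-1}(w_j)\le Cb_j$. Hence
$$\pi_N(w_j)\le Cb_j.\tag{8}$$

*Step 3: from covariances to the decrease in variance.* Set
$$T_j=\sum_z\nu_{k,w_j}(z+[0,a)^2)^{1/2}\,Y_z .$$
By (4), $T_j$ is $M_j$ plus a standard Gaussian independent of $\sigma$ and $\mathcal G_{j-1}$. The energy bound and (I) give $\mathbb ET_j^2\le C$.

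Let $\Delta_j=\mathbb E[m_P|\mathcal G_j]-\mathbb E[m_P|\mathcal G_{j-1}]$. Then $\mathbb E\Delta_j^2=V_{j-1}-V_j$. Since $T_j$ is $\mathcal G_j$-measurable and $M_j$ depends only on spins outside $P$,
$$\mathbb E[\Delta_jT_j]=\mathbb E\operatorname{Cov}(m_P,M_j\mid\mathcal G_{j-1})=b_j .$$
Thus $b_j^2\le C(V_{j-1}-V_j)$. Together with (7) and (8), this proves (6).

Finally, $v_k$ is nonincreasing and $v_0\le\langle F^2\rangle\le C$. Some $k\le n$ therefore has $v_{k-1}-v_k\le C/n$. For this $k$, (6) gives $v_n\le v_k\le Cn^{-1/2}$. ∎

### 4.4. From observations to traces

The observations (4) involve individual spins. We now show that finitely many averages of them carry almost the same information about any bounded function of the spins.

Given a dyadic number $s$, let $J$ range over the half-open dyadic squares of side $s$ with $\lambda(J)>0$. For $a\le s$, put $t_J=\sum_{z\in J}t_z$ and
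$$\bar Y_J=t_J^{-1/2}\sum_{z\in J}\sqrt{t_z}\,Y_z=u^a_J+\xi_J,\qquad u_J^a=\lambda(J)^{-1/2}\,\Phi^a(\lambda|_J).\tag{9}$$
The $\xi_J$ are independent standard Gaussians, independent of $\sigma$.

**Proposition 4.** *Suppose that $\lambda$ has compact support and $\sup_{y,s}\lambda(B(y,s))/s<\infty$. Then*
$$\lim_{s\to0}\ \limsup_{a\to0}\ \sup_{|H|\le1}\ \mathbb E\big|\mathbb E[H\mid Y]-\mathbb E[H\mid\bar Y]\big|=0,$$
*where the supremum is over measurable functions of $\sigma$.*

*Proof.* Constants in this proof may depend on $\lambda$. Let $\mathbb Q$ be the law under which the $Y_z$ are independent standard Gaussians, and define
$$Z_H=\Big\langle H\exp\sum_z\big(\sqrt{t_z}\,\sigma_zY_z-t_z/2\big)\Big\rangle,\qquad\bar Z_H=\mathbb E_{\mathbb Q}[Z_H\mid\bar Y].$$
The true law of $Y$ has density $Z_1$ with respect to $\mathbb Q$, and the two conditional expectations are $Z_H/Z_1$ and $\bar Z_H/\bar Z_1$. Since $|\bar Z_H|\le\bar Z_1$, their expected distance is at most
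$$\mathbb E_{\mathbb Q}|Z_H-\bar Z_H|+\mathbb E_{\mathbb Q}|Z_1-\bar Z_1| .$$

Take independent copies $\sigma,\sigma'$ under $\langle\cdot\rangle$. Let $\Pi$ be the orthogonal projection in $L^2(\lambda)$ onto the functions that are constant on each $J$, and set
$$R=\int XX'\,d\lambda,\qquad\bar R=\int(\Pi X)(\Pi X')\,d\lambda .$$
Gaussian integration gives
$$\mathbb E_{\mathbb Q}(Z_H-\bar Z_H)^2=\big\langle H(\sigma)H(\sigma')(e^R-e^{\bar R})\big\rangle.\tag{10}$$
Applying (10) with $H=1$ and with $2\lambda$ in place of $\lambda$ shows that $\langle e^{2\bar R}\rangle\le\langle e^{2R}\rangle$. By Cauchy–Schwarz, (10) is therefore at most
$$2\,\langle(R-\bar R)^2\rangle^{1/2}\,\langle e^{2R}\rangle^{1/2}.$$

Regard $G_a$ as an integral operator on $L^2(\lambda)$. Then
$$\langle(R-\bar R)^2\rangle=\|(1-\Pi)G_a(1-\Pi)\|_{\rm HS}^2 .$$
The growth condition on $\lambda$ gives $\iint|x-y|^{-1/2}d\lambda\,d\lambda<\infty$. By (I), $G_a\to G$ in Hilbert–Schmidt norm. Since $\Pi$ converges strongly to the identity as $s\to0$, the first factor vanishes in the iterated limit.

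It remains to bound $\langle e^{2R}\rangle$ uniformly for small $a$. Use a second dyadic grid, of fixed side $s_0$, and write $R=\sum_DR_D$ over its finitely many squares of positive mass. Put
$$\kappa_D=\iint_{D\times D}G_a^2\,d\lambda\,d\lambda\le Cs_0^{3/2}.$$
The odd moments of $R_D$ vanish. By (VI) and Cauchy–Schwarz on the sum over pairings,
$$\langle R_D^{2m}\rangle=\int_{D^{2m}}\langle X(x_1)\cdots X(x_{2m})\rangle^2\,d\lambda^{\otimes 2m}\le((2m-1)!!)^2\kappa_D^m\le(2m)!\,\kappa_D^m .$$
Thus $\langle e^{18R_D}\rangle\le2$ if $s_0$ is small enough.

Color the squares with nine colors so that the concentric doubles of squares of one color are disjoint. Given the spins outside these doubles, the corresponding $R_D$ are independent. Lemma 5 in the appendix, applied to both copies, bounds each conditional expectation of $e^{18R_D}$ by a constant. Hölder's inequality over the nine colors now gives $\langle e^{2R}\rangle\le C$. ∎

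## 5. Proofs of the main results in Section 3

*Proof of Proposition 1.* By Lemma 1(4), we may assume that $\infty\in\Omega$. Let $K=\partial\Omega$. By Lemma 1(2) and density, it suffices to consider
$$F=g(\Phi(f_1),\dots,\Phi(f_m)),\qquad f_i\in C_c^\infty(\Omega\cap\mathbb C),$$
where $|g|\le1$ and $|g(u)-g(v)|\le\ell\sum_i|u_i-v_i|$. Let $F^a$ be the same function of $\Phi^a$, and put $f=\ell\sum_i|f_i|$. Then $\Phi^a(f)\pm F^a$ are increasing functions of $\sigma$.

Fix $\varepsilon>0$. Take $P$ and $\lambda$ from Proposition 3, with $n$ so large that the bound there is below $\varepsilon^2$. Let
$$H^a=\langle F^a\mid\sigma_z,\ z\notin P\rangle .$$
By FKG, the functions $m_P\pm H^a$ are increasing. Applying FKG to these two functions under the conditional law given $Y$ gives
$$\operatorname{Var}(H^a\mid Y)\le\operatorname{Var}(m_P\mid Y).$$
By Proposition 4, there are then a fixed side length $s$ and functions $\psi_a$, with $|\psi_a|\le1$, such that
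$$\limsup_{a\to0}\ \mathbb E|H^a-\psi_a(\bar Y)|\le2\varepsilon .$$

Average over the noise in (9). By Jensen's inequality, the same bound holds with $\psi_a(\bar Y)$ replaced by $\tilde\psi_a(u^a)$, where $\tilde\psi_a$ is the convolution of $\psi_a$ with the standard Gaussian density. These functions are uniformly bounded and uniformly Lipschitz on a space of fixed finite dimension. Along a subsequence they converge locally uniformly to a function $\psi$. Let $u_J=\lambda(J)^{-1/2}\Phi(\lambda|_J)$. Then $\psi(u)$ is $\mathcal F(K)$-measurable.

Let $E$ be a continuous function, bounded by $1$, of finitely many variables $\Phi(f')$ with $f'\in C_c^\infty(\hat{\mathbb C}\setminus\overline P)$. For small $a$, its lattice version $E^a$ depends only on spins outside $P$, so $\langle F^aE^a\rangle=\langle H^aE^a\rangle$. Lemma 1(1) gives
$$\big|\mathbb E[(F-\psi(u))E]\big|\le2\varepsilon .$$
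By density, this holds for every $\mathcal F(\hat{\mathbb C}\setminus\overline P)$-measurable $E$ with $|E|\le1$. Since
$$\mathcal F(K)\subset\mathcal F_+(\hat{\mathbb C}\setminus\Omega)\subset\mathcal F(\hat{\mathbb C}\setminus\overline P),$$
we conclude that
$$\big\|\mathbb E[F\mid\mathcal F_+(\hat{\mathbb C}\setminus\Omega)]-\psi(u)\big\|_{L^1}\le2\varepsilon .$$
As $\varepsilon$ is arbitrary, the conditional expectation is $\mathcal F(K)$-measurable. ∎

*Proof of Theorem 1.* Let $V_1,\dots,V_m$ be distinct components of $\hat{\mathbb C}\setminus K$, with $m\ge2$. Let $\Omega$ be the component of $\hat{\mathbb C}\setminus\overline V_1$ containing $V_2$. It is simply connected, and $\partial\Omega\subset K$. By Proposition 1, $\mathcal F(\partial\Omega)$ splits $\mathcal F(\Omega)$ and $\mathcal F(\hat{\mathbb C}\setminus\Omega)$.

Conditional independence is preserved when a sub-$\sigma$-algebra of either side is added to the conditioning. By Lemma 1(3),
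$$\mathcal F(K)=\mathcal F(K\cap\Omega)\vee\mathcal F(K\setminus\Omega).$$
Hence $\mathcal F(K)$ also splits $\mathcal F(\Omega)$ and $\mathcal F(\hat{\mathbb C}\setminus\Omega)$.

Each $V_i$ lies in $\Omega$ or in its complement, and both cases occur. The family therefore divides into two smaller, conditionally independent families. Induction on $m$ proves the first statement.

For the second statement, take $K=\partial S$. Each component of its complement lies in $S$ or is disjoint from $\overline S$, and Lemma 1(3) applies. ∎

*Proof of Theorem 2.* The components $\Omega_i$ of $\hat{\mathbb C}\setminus K$ are simply connected, and $\partial\Omega_i\subset K$. Consider a product $F=F_0F_1\cdots F_m$ of bounded variables, where $F_0$ is $\mathcal F(K)$-measurable and $F_i$ is $\mathcal F(\Omega_i)$-measurable for $i\geq1$. By Lemma 1(3), such products span a dense subspace of $L^2(\mathcal F(\hat{\mathbb C}))$.

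Put $\hat F_i=\mathbb E[F_i\mid\mathcal F_+(\hat{\mathbb C}\setminus\Omega_i)]$, which is $\mathcal F(K)$-measurable by Proposition 1. Let $E$ be bounded and $\mathcal F_+(K)$-measurable. In the product $FE$, all factors other than $F_i$ are $\mathcal F_+(\hat{\mathbb C}\setminus\Omega_i)$-measurable. We may therefore replace the factors one at a time, and obtain
$$\mathbb E[FE]=\mathbb E[F_0\hat F_1\cdots\hat F_mE].$$
Thus $\mathbb E[F\mid\mathcal F_+(K)]$ is $\mathcal F(K)$-measurable for all $F$ in a dense subspace. This proves the theorem. ∎

*Proof of Corollary 1.* Let $\ell_t$ be the horizontal line at height $t$. Mollification along the line shows that $\mathcal F(\ell_t)=\sigma(\varphi_t)$. Theorem 1, applied to $\ell_t\cup\{\infty\}$, gives the Markov property. Stationarity and reversibility follow from (I).

Each trace on $\ell_0$ is the $L^2$ limit of its upward translates, so $\mathcal F(\ell_0)\subset\mathcal F(\{t>0\})$. Each such trace is also fixed by $\theta$. Theorem 1 therefore gives
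$$\mathbb E[\overline{\theta F}\,F]=\big\|\mathbb E[F\mid\mathcal F(\ell_0)]\big\|_{L^2}^2,\qquad F\in L^2(\mathcal F(\{t>0\})).$$
Hence conditional expectation induces a unitary map from the Osterwalder–Schrader space onto $L^2(\sigma(\varphi_0))$. By the Markov property, it carries time translations to the transition semigroup. Finally, on any probability space the bounded multiplication operators form a maximal abelian algebra with cyclic vector $1$. ∎

## 6. Discussion

The proof uses the boundary exponent $1/2$ of the Ising model at its limit. Proposition 2 makes the sum of the squared influences bounded but not small, so each scale removes only an amount of variance of order $v_k^2$. This is why many scales are needed. The argument gives no useful bound on the resolution at which the trace has to be known.

Connectedness of $K$ enters through the crossing estimate and through the construction of the measures $\nu_{k,w}$. We have not proved Theorem 2 without it, but we expect that it is unnecessary.

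**Conjecture 1.** For every compact set $K\subset\mathbb C$, we have $\mathcal F_+(K)=\mathcal F(K)$.

Another natural extension is to the massive fields obtained by adding a magnetic field or by changing the temperature. Inequality (IV) is uniform in the external field, which suggests that the magnetic case is accessible. The present proof, however, uses Möbius covariance to treat unbounded boundaries. In three dimensions we have no substitute for Lemma 3 or Proposition 2.

## Appendix: Auxiliary results for Section 4

**Lemma 5.** *Suppose that there is no external field in $\Lambda_{2s}(y)$, and fix any spins on its boundary. Then the law of the spins in $\Lambda_s(y)$ has density between $c$ and $C$ with respect to their law under $\langle\cdot\rangle$.*

*Proof.* Let $Z(\eta,\eta')$ be the partition function of the annulus, with spins $\eta$ on its outer boundary and $\eta'$ on its inner boundary. By FKG, $\log Z$ has nonnegative mixed differences in $(\eta,\eta')$. Hence
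$$1\le\frac{Z(\eta,\eta')Z(-,-)}{Z(\eta,-)Z(-,\eta')}\le\Big(\frac{Z(+,+)}{Z(+,-)}\Big)^2 .$$
By the Edwards–Sokal coupling, $Z(+,-)/Z(+,+)$ is the probability that the wired annulus has no crossing. This is at least $c$ by (II).

Thus $Z(\eta,\eta')$ is within a constant factor of a function of $\eta$ times a function of $\eta'$. The laws of the inner spins under any two boundary conditions are therefore comparable, and their law under $\langle\cdot\rangle$ is an average of these laws. ∎

**Lemma 6.** *Suppose that $y$ is a site, $h=0$ on $\Lambda_{2s}(y)$, and $a/s$ is small. Then*
$$\mathbf P_h(y\leftrightarrow\partial\Lambda_s(y))\ge c(a/s)^{1/8}.$$
*Moreover, every rectangle in $\Lambda_s(y)$ with sides at least $s/\rho$ has a positive crossing in either prescribed direction with probability at least $c(\rho)>0$.*

*Proof.* By Lemma 5, applied to both copies, we may assume that $h=0$. Let $y'=y+10s$. By (I) and Lemma 2(i),
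$$\mathbf P_0(y\leftrightarrow y')\ge c(a/s)^{1/4}.$$
This event requires both $y\leftrightarrow\partial\Lambda_s(y)$ and $y'\leftrightarrow\partial\Lambda_s(y')$. Applying (1) at $y'$ gives the first claim.

The event also requires a positive crossing from $\partial\Lambda_s(y)$ to $\partial\Lambda_{3s}(y)$. Applying (1) at both $y$ and $y'$ shows that such a crossing has probability at least $c$. By symmetry, a $6s\times2s$ rectangle is crossed in the short direction with probability at least $c/4$.

Under $\mathbf P_0$, the positive edges form an invariant, positively associated percolation. Thus (V) bounds the crossing probability in the long direction from below. This holds at every scale, and gluing rectangles gives every aspect ratio. ∎

**Lemma 7.** *Let $K\subset\mathbb C$ be compact and connected, let $w\in K$, and let $0<\rho_*\le\rho<\operatorname{diam}K/2$. There is a probability measure $\nu$ on $K\cap\overline B(w,\rho)$ such that*

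- *$I(\nu)\le C\rho^{-1/4}$;*
- *for $s\ge\rho_*$, its support is covered by $C\max(1,(\rho/s)^{1/3})$ discs of radius $s$;*
- *$\nu(B(y,s))\le Cs/\rho_*$ for all $y$ and $s$.*

*Here $C$ is an absolute constant.*

*Proof.* Start from $\overline B(w,\rho)$. Given a disc $\overline B(y,s)$ with $y\in K$, connectedness provides $y'\in K$ with $|y'-y|=s/2$. Replace the disc by $\overline B(y,s/8)$ and $\overline B(y',s/8)$.

After $i$ steps there are $2^i$ discs of radius $s_i=8^{-i}\rho$, separated by gaps of at least $2s_i$. Stop at the first $m$ with $s_m\le\rho_*$. This proves the covering bound for any measure on the final discs.

In each final disc, with center $y$, choose a Borel map $t\mapsto y_t\in K$ on $[0,s_m]$ with $|y_t-y|=t$. For instance, take the lexicographically smallest such point. Place mass $2^{-m}$ in the disc by pushing forward normalized Lebesgue measure. Since $|y_t-y_{t'}|\ge|t-t'|$, we obtain $\nu(B(y,s))\le2s/s_m\le Cs/\rho_*$.

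Finally, sort pairs of points by the generation at which they separate. This gives
$$I(\nu)\le C\sum_{i=0}^m2^{-i}s_i^{-1/4}=C\rho^{-1/4}\sum_{i=0}^m2^{-i/4}\le C\rho^{-1/4}.\qquad∎$$
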